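\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{question}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\pr}{\mathrm{pr}}
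\newcommand{\para}{\mathrm{par}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}

\title{The regular inverse Galois problem for $\ell$-adic Lie groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the compact $\ell$-adic Lie groups that are Galois groups of regular, finitely ramified extensions of $\F_q(t)$ for some $q$ prime to $\ell$. They are the groups that have semisimple Lie algebra and are topologically generated by quasi-unipotent elements, and each of them occurs for all large $q$ prime to $\ell$ and to its order. We deduce that every compact $\ell$-adic Lie group with semisimple Lie algebra is the Galois group of an everywhere unramified regular extension of a hyperelliptic function field over a finite field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
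Fix a prime $\ell$, and let $\Gamma$ be a compact $\ell$-adic Lie group, that is, a closed subgroup of some $\GL_n(\Z_\ell)$. Let $\fg$ be its Lie algebra over $\Q_\ell$.

\subsection{The inverse problem for $\ell$-adic Lie groups}
Let $U$ be a smooth geometrically connected curve over a finite field $\F_q$ of characteristic different from $\ell$. We call a continuous homomorphism $\pi_1(U)\to\Gamma$ \emph{regular} if its restriction to $\pi_1(U_{\ov\F_q})$ is surjective. It then cuts out a finitely ramified extension of $\F_q(U)$ with group $\Gamma$ and with constant field $\F_q$.

\begin{question}\label{question}
For which $\Gamma$ does there exist a regular homomorphism $\pi_1(U)\to\Gamma$ with $U$ open in $\PP^1_{\F_q}$? For which $\Gamma$ does there exist one with $U$ projective?
\end{question}

For finite $\Gamma$ the first part is the regular inverse Galois problem over $\F_q$. Fried and V\"olklein (\cite{FV}) solved it over $\F_p$ for all but finitely many $p$, and Pop (\cite{Pop96}) for all large $q$. Their bound on $q$ depends on the group, so one cannot pass to an inverse limit, and in fact the statement fails for infinite groups. For instance, every finite quotient of $\Z_\ell\rtimes\{\pm1\}$ occurs for large $q$, whereas by class field theory the group itself occurs for no $q$. Obstructions of this kind underlie Fried's theory of modular towers (\cite{Fried}) and were studied further by Cadoret (\cite{Cadoret}).

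The second part of Question \ref{question} is the function field counterpart of the unramified Fontaine--Mazur conjecture, which predicts that over a number field only finite groups occur. Over function fields there are infinite examples, found by Ihara (\cite{Ihara}) and by Frey, Kani and V\"olklein (\cite{FKV}). See \cite{AH} for a discussion of this analogue.

The known infinite examples come from two sources. The first is geometry: families of abelian varieties, rigid local systems (\cite{KatzRLS}) and rigid automorphic data (\cite{Yun}). Here one computes the group, and has little freedom to choose it. The second is the lifting method of Ramakrishna (\cite{Ram}), which was carried over to function fields by B\"ockle and Khare (\cite{BK}), and extended to general split reductive groups by Fakhruddin, Khare and Patrikis (\cite{FKP21}, \cite{FKP22}). Under hypotheses on $\ell$ and on a given residual representation, it produces lifts whose image contains a congruence subgroup. Finitely ramified lifts are now known to exist for every residual representation into $\GL_n$ (\cite{Lift}); for recent constructions with large image over $\Q$, see \cite{LM} and \cite{Ray}.

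For an arbitrary $\Gamma$, the lifting method meets the following obstacles.
\begin{itemize}
\item It needs a realization of a finite quotient of $\Gamma$ as its input, with local restrictions that lift.
\item At its auxiliary primes, inertia acts through unipotent elements close to the identity. If $\fg$ is anisotropic, for instance if $\Gamma$ is the norm one group of a division algebra, then $\Gamma$ has no such elements other than $1$.
\item Even when $\fg$ is split, the inertia groups at the auxiliary primes are in general infinite. No finite base change then makes the result unramified.
\end{itemize}

\subsection{Main theorems}
We call $\gamma\in\Gamma$ \emph{quasi-unipotent} if the eigenvalues of $\Ad(\gamma)$ on $\fg$ are roots of unity. Only finitely many primes divide the supernatural order of $\Gamma$. Let $\Sigma$ consist of these primes and $\ell$, and let $N_\Gamma$ be the product of the primes in $\Sigma$.

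\begin{thmalph}[See Theorem \ref{mainthm} and \S\ref{proofs}]\label{thmA}
The following are equivalent.
\begin{enumerate}
\item For some $q$ prime to $\ell$ and some dense open $U\subset\PP^1_{\F_q}$, there is a regular homomorphism $\pi_1(U)\to\Gamma$.
\item The Lie algebra $\fg$ is semisimple, and $\Gamma$ is topologically generated by quasi-unipotent elements.
\item For every sufficiently large $q$ prime to $N_\Gamma$, there are a dense open $U\subset\PP^1_{\F_q}$ and a regular homomorphism $\pi_1(U)\to\Gamma$.
\end{enumerate}
\end{thmalph}

\begin{rmk} $ $
\begin{itemize}
\item The new assertion is that (2) implies (3). That (1) implies (2) follows in a standard way from theorems of Grothendieck, Deligne and Lafforgue.
\item There is no restriction on $\ell$, on the form of $\fg$, or on the finite quotients of $\Gamma$. The zero Lie algebra counts as semisimple, and in that case we recover the theorem of Fried and V\"olklein.
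\item Every semisimple Lie algebra over $\Q_\ell$ is the Lie algebra of a group satisfying (2): see Corollary \ref{liealg}.
\item The number of branch points is independent of $q$, and a positive proportion of all branch loci of that degree carry a regular homomorphism onto $\Gamma$.
\item We prove no existence result for small $q$, where the problem is open already for finite groups, or in the characteristics dividing $N_\Gamma$.
\end{itemize}
\end{rmk}

On projective curves the condition on generators disappears.

\begin{thmalph}[See \S\ref{proofs}]\label{thmB}
There is a smooth projective curve $X$ over a finite field of characteristic different from $\ell$ with a regular homomorphism $\pi_1(X)\to\Gamma$ if and only if $\fg$ is semisimple.

More precisely, let $\fg$ be semisimple and let $g\gg_\Gamma0$. There is $\delta>0$ with the following property. For all large $q$ prime to $2N_\Gamma$, and for a proportion at least $\delta$ of the squarefree polynomials $f\in\F_q[t]$ of degree $2g+2$, the smooth projective curve $y^2=f(t)$ admits a regular homomorphism onto $\Gamma$.
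\end{thmalph}

\subsection{Strategy of proof}
We keep the number of branch points fixed and move them. The arithmetic fundamental group $\mc A$ of the space of branch loci acts on an $\ell$-adic manifold $R$ of surjections from the geometric fundamental group of the punctured line onto $\Gamma$. A branch locus $b$ over $\F_q$ carries a regular homomorphism as soon as $\Frob_b\in\mc A$ fixes a point of $R$ up to conjugation. This description of arithmetic local systems as fixed points is familiar from \cite{dJ} and \cite{Litt}. The \v{C}ebotarev theorem only approximates a given element of $\mc A$ by Frobenius elements, so we need fixed points that survive perturbation.

\subsubsection*{\textbf{Step 1: A fixed point}}
Let $\mc A^0\subset\mc A$ be the geometric monodromy group. We find $\rho\in R$ whose stabilizer meets every coset of $\mc A^0$. The point $\rho$ is a Harbater--Mumford tuple $(g_1,g_1^{-1},\dots,g_s,g_s^{-1})$. The Galois stability of such tuples is well known for finite groups (\cite{Fried}, \cite{Pop94}, \cite{DE}), and the braids we use are those of the Conway--Parker argument in \cite{FV}.

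\subsubsection*{\textbf{Step 2: Making the fixed point non-degenerate}}
The tangent vectors at $\rho$ fixed by an element $\varphi$ of the stabilizer form the analogue of an adjoint Selmer group. We shrink this space by composing $\varphi$ with braids that carry a pair of branch points around a loop in $\ker\rho$. The removal of a Selmer class together with a dual class is due to Ramakrishna, and the use of elements at which the representation is trivial to Hamblen and Ramakrishna (\cite{HR}). We take from \cite[\S6]{FKP21} the use of Lazard's vanishing theorem to see that the classes are non-zero on $\ker\rho$, and the principle that vanishing up to bounded torsion suffices for a good enough approximate solution to be corrected to an exact one. Unlike auxiliary primes, the braids add no ramification. This is why we can treat anisotropic groups and finite inertia.

\subsubsection*{\textbf{Step 3: Passing to Frobenius elements}}
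By Hensel's lemma, every element of $\mc A$ close to $\varphi$ has a fixed point up to conjugation. We thus get an open subset of $\mc A$ meeting every coset of $\mc A^0$, and such a set contains Frobenius elements for all large $q$.

\medskip
In \S\ref{prelim} we recall what we need about the universal punctured line. The three steps occupy \S\ref{fixed}, \S\ref{tangent} and \S\ref{main}, and \S\ref{examples} gives examples. Appendix \ref{groups} contains the facts on $\ell$-adic Lie groups used along the way.

\subsection{Notation and conventions}
Homomorphisms, cocycles and cohomology of profinite groups are continuous, and ``generate'' means ``generate topologically''. For $a\in\wh\Z^\times$ and a conjugacy class $C\subset\Gamma$, we write $C^a$ for the class of $a$-th powers of elements of $C$. It depends only on the image of $a$ in $\Z_\Sigma^\times=\prod_{p\in\Sigma}\Z_p^\times$. Given a homomorphism into $\Gamma$, we let its source act on $\fg$ through $\Ad$, and we often omit $\Ad$ from the notation.

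\section{Preliminaries on the universal punctured line}\label{prelim}

Let $n_\Gamma$ be the integer of Lemma \ref{frattini}. The following is in force until the end of \S\ref{mainsub}.

\begin{assumption}\label{ass}
The Lie algebra $\fg$ is semisimple. We are given a non-empty finite set $\mc C$ of conjugacy classes of quasi-unipotent elements, and a list $(C_1,\dots,C_s)$ of members of $\mc C$, such that:
\begin{itemize}
\item the union of the classes in $\mc C$ generates $\Gamma$;
\item each $C\in\mc C$ occurs at least $3n_\Gamma$ times in the list;
\item for $C\in\mc C$ and $a\in\wh\Z^\times$, the class $C^a$ lies in $\mc C$ and occurs in the list as often as $C$ does.
\end{itemize}
\end{assumption}

Put $r=2s$ and $N=N_\Gamma$. Let $B$ be the scheme over $\Z[1/N]$ of monic polynomials of degree $r$ with invertible discriminant. Let $\mc U\subset\PP^1_B$ be the complement of the zero locus of the universal polynomial. The morphism $\mc U\to B$ has the section $\infty$.

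Fix $\ov\Q\subset\CC$, and let $\ov K$ be the algebraic closure of $\Q(\epsilon)$ in $\bigcup_m\ov\Q((\epsilon^{1/m}))$. Our base point $\bar b\in B(\ov K)$ is the polynomial
\[
f_\epsilon(t)=\prod_{j=1}^s(t-j)(t-j-\epsilon).
\]
Let $\Pi$ be the maximal pro-$\Sigma$ quotient of $\pi_1(\mc U_{\bar b},\infty)$. The elements of $\ov K$ converge for small real $\epsilon>0$. This identifies $\Pi$ with the pro-$\Sigma$ completion of the topological fundamental group of $\PP^1(\CC)\setminus\{f_\epsilon=0\}$ for such $\epsilon$. A standard system of loops around the roots gives a presentation
\[
\Pi=\langle\gamma_1,\dots,\gamma_r\mid\gamma_1\cdots\gamma_r=1\rangle
\]
in which $c_j:=\gamma_{2j-1}\gamma_{2j}$ is freely homotopic to the circle $|t-j|=1/3$.

Let $\mc A=\pi_1(B,\bar b)$, and let $\mc A^0\subset\mc A$ be the image of $\pi_1(B_{\ov\Q},\bar b)$. Since $B$ is normal, $\pi_1(B_\Q,\bar b)$ surjects onto $\mc A$, so $\mc A^0$ is a closed normal subgroup. We use the following standard facts.

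\begin{prop}\label{standard} $ $
\begin{enumerate}
\item The section $\infty$ defines a continuous action of $\mc A$ on $\Pi$. For $b\in B(\F_q)$, the geometrically pro-$\Sigma$ quotient of $\pi_1(\mc U_b)$ is isomorphic to $\Pi\rtimes\wh\Z$, where $1\in\wh\Z$ acts through a Frobenius element $\Frob_b\in\mc A$. The inertia groups correspond to the conjugates of the subgroups generated by the $\gamma_i$.
\item Let $\chi\colon\mc A\to\Z_\Sigma^\times$ be the cyclotomic character, and let $\pi_\varphi\in S_r$ be the permutation of the roots induced by $\varphi\in\mc A$. Then $\varphi(\gamma_i)$ is conjugate to $\gamma_{\pi_\varphi(i)}^{\chi(\varphi)}$.
\item For $1\le i<r$, some element of $\mc A^0$ acts by the Artin automorphism $\gamma_i\mapsto\gamma_i\gamma_{i+1}\gamma_i^{-1}$, $\gamma_{i+1}\mapsto\gamma_i$, fixing the other generators.
\item For every prime $p\nmid N$, the image of $\pi_1(B_{\ov\F_p})$ in $\mc A$ is $\mc A^0$.
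\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the homotopy exact sequence for the complement of a relative normal crossings divisor in a smooth proper family with a section (\cite[XIII, 4.3, 4.4]{SGA1}). It applies because the primes in $\Sigma$ are invertible on $B$. Part (2) is the branch cycle lemma, and (3) is the usual monodromy action of the braid group $\pi_1(B(\CC))$.

For (4), let $B'\to B$ be the $S_r$-cover on which the roots are ordered. It is isomorphic to $\mathbb A^1\times\mathbb G_m\times M_{0,r+1}$, so it has geometrically connected fibres and is the complement of a relative normal crossings divisor in a smooth proper $\Z[1/N]$-scheme. Every finite \'etale cover of $B'$ is tame along this divisor, whose generic points have characteristic zero. By the tame specialization theorem (\cite[XIII, \S2]{SGA1}, \cite[\S8.17]{KatzESDE}), the geometric monodromy group of such a cover is the same in all fibres. The assertion for $B$ follows.
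\end{proof}

\begin{lemma}\label{cheb}
Let $W\subset\mc A$ be stable under conjugation, and suppose that the interior of $W$ meets every coset of $\mc A^0$. Then there is $\delta>0$ such that, for all large $q$ prime to $N$, at least $\delta q^r$ points $b\in B(\F_q)$ have $\Frob_b\in W$.
\end{lemma}

\begin{proof}
For each $\varphi$ in the interior of $W$, choose an open normal subgroup $H_\varphi$ with $\varphi H_\varphi\subset W$. The open sets $\varphi H_\varphi\mc A^0$ cover $\mc A$. Choose a finite subcover, and let $H$ be the intersection of the corresponding $H_\varphi$. Put $G=\mc A/H$, and let $G^0$ be the image of $\mc A^0$. Then every coset of $G^0$ contains an element whose whole preimage lies in $W$.

By Proposition \ref{standard}(4), the $G$-cover of $B$ defined by $H$ has geometric monodromy group $G^0$ in each characteristic prime to $N$. By the \v{C}ebotarev theorem for varieties over finite fields (\cite{Lang}), the Frobenius classes of the points of $B(\F_q)$ are therefore equidistributed in one coset of $G^0$, with relative error $O(q^{-1/2})$. The implied constant comes from the Lang--Weil estimate for twists of the fibres of one scheme of finite type over $\Z[1/N]$, so it does not depend on the characteristic. Any $\delta<1/|G^0|$ will do.
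\end{proof}

\section{Harbater--Mumford tuples: constructing a fixed point}\label{fixed}

Let $\mc N\subset\Pi$ be the closed normal subgroup generated by $c_1,\dots,c_s$, and let $\pr\colon\Pi\to\Delta:=\Pi/\mc N$ be the projection. The group $\Delta$ is free pro-$\Sigma$ on the elements
\[
\delta_j=\pr(\gamma_{2j-1})=\pr(\gamma_{2j})^{-1},\qquad 1\le j\le s.
\]
Let $\mc H\subset\mc A$ be the stabilizer of $\mc N$, and put $\mc H^0=\mc H\cap\mc A^0$. These are closed subgroups, and they act on $\Delta$.

\subsection{The stabilizer of $\mc N$}
Let $\Delta^{(j)}$ be the closed subgroup generated by the $\delta_k$ with $k\ne j$. For $w\in\Delta^{(j)}$, let $\alpha_{j,w}$ be the automorphism of $\Delta$ that sends $\delta_j$ to $w\delta_jw^{-1}$ and fixes the other generators.

\begin{lemma}\label{braids}
The image of $\mc H^0$ in $\Aut(\Delta)$ contains all permutations of the $\delta_j$ and all the $\alpha_{j,w}$.
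\end{lemma}

\begin{proof}
View a homomorphism with source $\Pi$ as the tuple of its values on the $\gamma_i$. Precomposition with an Artin automorphism, or with its inverse, replaces two adjacent entries $(x,y)$ by $(xyx^{-1},x)$, or by $(y,y^{-1}xy)$. Applying either move twice gives
\[
(x,x^{-1},y)\longmapsto(y,x,x^{-1})\qquad\text{and}\qquad
(x,x^{-1},y)\longmapsto(y,y^{-1}xy,y^{-1}x^{-1}y).
\]
So a block $(x,x^{-1})$ can be carried to any position without changing any entry. It can also be conjugated by any other entry and then returned to its place.

Apply this to the tuple $\pr=(\delta_1,\delta_1^{-1},\dots,\delta_s,\delta_s^{-1})$. If $\alpha$ is a permutation of the $\delta_j$, or $\alpha=\alpha_{j,\delta_k}$ with $k\neq j$, we obtain $\beta\in\mc A^0$ with $\pr\circ\beta=\alpha\circ\pr$. Comparing kernels shows that $\beta\in\mc H^0$, and $\beta$ induces $\alpha$. Finally, the image of $\mc H^0$ is closed and $w\mapsto\alpha_{j,w}$ is a continuous anti-homomorphism, so the image contains every $\alpha_{j,w}$.
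\end{proof}

\begin{lemma}\label{galois}
Every coset of $\mc A^0$ contains an element $\varphi\in\mc H$ with $\pi_\varphi=1$.
\end{lemma}

\begin{proof}
Let $\sigma\in\mathrm{Gal}(\ov\Q/\Q)$ act on $\ov K$ through the coefficients of Puiseux series. This defines an element of $\pi_1(B_\Q,\bar b)$ lifting $\sigma$. Let $\varphi_\sigma$ be its image in $\mc A$. Every coset of $\mc A^0$ contains some $\varphi_\sigma$, and $\varphi_\sigma$ fixes the roots of $f_\epsilon$. It remains to show that the class of finite \'etale covers $Y\to\mc U_{\bar b}$ on which every $c_j$ acts trivially is stable under $Y\mapsto{}^\sigma Y$.

Let $\mc O_m$ be the strictly henselian discrete valuation ring of algebraic power series in $\epsilon^{1/m}$ over $\ov\Q$. Put $V_m=\PP^1_{\mc O_m}\setminus\{f_\epsilon=0\}$. This is a regular scheme with special fibre $\PP^1_{\ov\Q}\setminus\{1,\dots,s\}$. By Abhyankar's lemma and purity of the branch locus, $Y$ extends to a finite \'etale cover of $V_m$ when $m$ is sufficiently divisible. Its special fibre $Y_0$ does not depend on $m$, and $({}^\sigma Y)_0={}^\sigma(Y_0)$.

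The cover of $V_m$ is defined over an \'etale neighbourhood of $\epsilon^{1/m}=0$. It therefore gives a topological covering of the family of punctured spheres over a small complex disc. The circle $|t-j|=1/3$ lies in every fibre of this family. It represents $c_j$ for $\epsilon>0$, and a loop around the puncture $j$ for $\epsilon=0$. Thus $c_j$ acts trivially on $Y$ if and only if $Y_0$ is unramified at $t=j$. This condition is invariant under $\sigma$.
\end{proof}

\subsection{The fixed point}
Let $\mc Y$ be the set of surjective homomorphisms $\eta\colon\Delta\to\Gamma$ with $\eta(\delta_j)\in C_j$ for all $j$. We view its elements as generating $s$-tuples.

\begin{lemma}\label{transitive}
The group generated by the $\alpha_{j,w}$ acts transitively on $\mc Y$.
\end{lemma}

\begin{proof}
Suppose that the entries of a tuple indexed by a set $I$ generate $\Gamma$. For $j\notin I$, precomposition with a suitable $\alpha_{j,w}$ replaces the $j$-th entry by any chosen element of $C_j$, and changes no other entry.

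Let $\eta,\eta'\in\mc Y$. By Lemma \ref{frattini} there are index sets $I$ and $I'$, of size at most $n_\Gamma$, on which the entries of $\eta$ and of $\eta'$ respectively generate $\Gamma$. Each class occurs at least $3n_\Gamma$ times. So there is a set $J$, disjoint from $I\cup I'$, with a bijection $J\to I$ that preserves the classes.

We now change $\eta$ in three stages. Using $I$, make the entries in $J$ copies of those in $I$. Using $J$, make all entries outside $J$ equal to those of $\eta'$. Using $I'$, do the same for the entries in $J$.
\end{proof}

The union of the classes in $\mc C$ contains a generating set with at most $n_\Gamma$ elements. Hence we may fix $\eta\in\mc Y$ that has three disjoint generating subtuples. In particular:
\begin{equation}\label{redundant}
\text{the tuple $\eta$ still generates $\Gamma$ after any two of its entries are removed.}
\end{equation}
Put $\rho=\eta\circ\pr$, and define
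\[
\mc S=\{\varphi\in\mc H:\rho\circ\varphi=\rho\},\qquad\mc S^0=\mc S\cap\mc A^0.
\]

\begin{prop}\label{fixedpoint}
The group $\mc S$ meets every coset of $\mc A^0$.
\end{prop}

\begin{proof}
Take $\varphi$ in the given coset as in Lemma \ref{galois}, and put $a=\chi(\varphi)$. By Proposition \ref{standard}(2), the surjection $\eta\circ\varphi$ sends $\delta_j$ into $C_j^a$. By Assumption \ref{ass}, the list $(C_j^a)_j$ is a permutation of $(C_j)_j$. So Lemma \ref{braids} gives $\beta_1\in\mc H^0$ with $\eta\circ\varphi\beta_1\in\mc Y$. Lemmas \ref{braids} and \ref{transitive} then give $\beta_2\in\mc H^0$ with $\eta\circ\varphi\beta_1\beta_2=\eta$.
\end{proof}

\section{Annihilating the fixed tangent vectors}\label{tangent}

\subsection{The tangent space}
Put $D_{2j-1}=C_j$ and $D_{2j}=C_j^{-1}$. Let $R$ be the set of surjective homomorphisms $\Pi\to\Gamma$ that send $\gamma_i$ into $D_i$ for all $i$. It contains $\rho$.

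Let $\Pi$ act on $\fg$ through $\rho$. Let $Z^1_\para(\Pi,\fg)$ be the space of cocycles $x$ with $x(\gamma_i)\in(1-\rho(\gamma_i))\fg$ for all $i$, and let $T$ be its image in $H^1(\Pi,\fg)$. Define $Q\subset H^1(\Delta,\fg)$ in the same way, using the $\delta_j$. Inflation makes $Q$ a subspace of $T$. An element $\varphi\in\mc S$ acts on $T$ by
\[
A_\varphi(x)=x\circ\varphi.
\]
This operator preserves $Q$, and $A_{\varphi\psi}=A_\psi A_\varphi$.

\begin{lemma}\label{manifold}
The set $R$ is an $\ell$-adic analytic submanifold of $\Gamma^r$, with tangent space $Z^1_\para(\Pi,\fg)$ at $\rho$. Moreover $\dim T=2\dim Q$.
\end{lemma}

\begin{proof}
The class $D_i$ is an orbit of the compact group $\Gamma$, hence a submanifold. Right translation identifies its tangent space at $g_i$ with $(1-g_i)\fg$. Consider the product map $\prod D_i\to\Gamma$ at a generating tuple $(g_i)$, and put $z_i=g_1\cdots g_i$ and $z_0=1$. The derivative is $(\xi_i)\mapsto\sum z_{i-1}\xi_i$, and its image is $\sum(z_{i-1}-z_i)\fg$. A linear form vanishing on this image is invariant under all the $z_i$, hence under $\Gamma$. It is zero because $\fg=[\fg,\fg]$.

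The product map is therefore a submersion at generating tuples. Generation is an open condition by Lemma \ref{frattini}, so $R$ is a submanifold. The kernel of the derivative at $\rho$ is $Z^1_\para(\Pi,\fg)$.

Put $d=\sum_j\dim C_j$. Since $\fg^\Gamma=0$, the coboundaries have dimension $\dim\fg$. Thus $\dim T=2d-2\dim\fg$ and $\dim Q=d-\dim\fg$.
\end{proof}

For $v\in\fg$, let $\iota_j(v)\in Q$ be the class of the cocycle that sends $\delta_j$ to $(1-\eta(\delta_j))v$ and the other generators to $0$. These classes span $Q$. We have $\sum_j\iota_j(v)=0$, since the sum of the cocycles is a coboundary.

\begin{lemma}\label{duality}
Let $\varphi\in\mc S$, and let $a\in\Z_\ell^\times$ be the $\ell$-component of $\chi(\varphi)$. If $A_\varphi|_Q$ has no eigenvalue in $\{1,a,a^{-1}\}$, then $A_\varphi-1$ is invertible on $T$.
\end{lemma}

\begin{proof}
The space $T$ is the image of $H^1_c\to H^1$ for the local system $\fg$ on the punctured sphere. Poincar\'e duality and the Killing form give a perfect pairing on $T$.

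The monodromy along the circle $c_j$ is trivial. Up to sign, $\iota_j(v)$ is Poincar\'e dual to the twisted cycle formed by this circle and the flat section $v$. Any two such cycles can be made disjoint, so $Q$ is isotropic. By Lemma \ref{manifold}, the pairing identifies $T/Q$ with the dual of $Q$.

Next we check that $A_\varphi$ multiplies the pairing by $a^{\pm1}$. Move the base point to a nearby complex point of $B$ with algebraically independent coordinates. Lift $\varphi$ to the absolute Galois group of $\Q(B)$, and let $F$ be the fixed field of the lift. Since $\rho\circ\varphi=\rho$, the homomorphism $\rho$ extends to $\pi_1(\mc U_F)$, trivially along the section $\infty$. Thus $\fg$, with its Killing form, is a lisse sheaf on $\mc U_F$, and the lift of $\varphi$ acts on $T$ by $A_\varphi^{\pm1}$. The \'etale Poincar\'e pairing $T\times T\to\Q_\ell(-1)$ is Galois equivariant and agrees with the topological one. This proves the claim.

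The eigenvalues of $A_\varphi$ on $T/Q$ are therefore of the form $a^{\pm1}/\lambda$, with $\lambda$ an eigenvalue on $Q$. The lemma follows.
\end{proof}

\subsection{Moving a pair of branch points around a loop in the kernel}
Let $w\in\Delta^{(j)}\cap\ker\eta$. Coboundaries vanish on $\ker\eta$, so $x(w)\in\fg$ is well defined for $x\in Q$. Define
\[
E_{j,w}\colon Q\to Q,\qquad E_{j,w}(x)=\iota_j(x(w)).
\]
The cocycle defining $\iota_j(v)$ vanishes on $\Delta^{(j)}$, so $E_{j,w}^2=0$.

\begin{lemma}\label{elementary}
There is $\psi\in\mc S^0$ with $A_\psi|_Q=1+E_{j,w}$.
\end{lemma}

\begin{proof}
Let $\psi\in\mc H^0$ induce $\alpha_{j,w}$, as in Lemma \ref{braids}. Since $\eta(w)=1$, we have $\psi\in\mc S^0$. For a cocycle $x$ on $\Delta$,
\[
x(w\delta_jw^{-1})=x(\delta_j)+(1-\eta(\delta_j))\,x(w),
\]
and $\alpha_{j,w}$ fixes the other generators.
\end{proof}

A $\Gamma$-stable subspace of $\fg$ is an ideal, and its orthogonal complement for the Killing form is a $\Gamma$-stable complement. So $\fg=\bigoplus_i\fg_i$ with each $\fg_i$ irreducible over $\Q_\ell$ under $\Gamma$. Correspondingly $Q=\bigoplus_iQ_i$. Each $Q_i$ is stable under $\mc S$ and under the operators $E_{j,w}$.

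\begin{lemma}\label{detect}
Let $x\in Q_i$ be non-zero, and let $y$ be a non-zero linear form on $Q_i$. Then there are $j$ and $w\in\Delta^{(j)}\cap\ker\eta$ with $y(E_{j,w}x)\ne0$.
\end{lemma}

\begin{proof}
The linear forms $y_j=y\circ\iota_j$ on $\fg_i$ are not all zero, and their sum is zero. Hence $y_j\ne0$ and $y_k\neq0$ for two distinct indices $j$ and $k$.

We claim that $x$ has non-zero restriction to $\Delta^{(j)}$ or to $\Delta^{(k)}$. If not, represent $x$ by a cocycle that vanishes on $\Delta^{(j)}$. On $\Delta^{(k)}$ this cocycle is the coboundary of some $v\in\fg_i$. Then $v$ is fixed by $\eta(\delta_m)$ for all $m\ne j,k$. By \eqref{redundant} it is fixed by $\Gamma$, so $v=0$. Thus $x=0$, a contradiction.

Say that the restriction to $\Delta^{(j)}$ is non-zero. By \eqref{redundant}, $\eta$ maps $\Delta^{(j)}$ onto $\Gamma$. By Lemma \ref{lazard}, the values $x(w)$ for $w\in\Delta^{(j)}\cap\ker\eta$ span $\fg_i$. So $y(E_{j,w}x)=y_j(x(w))$ is non-zero for some such $w$.
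\end{proof}

\begin{prop}\label{nondeg}
Every coset of $\mc A^0$ contains an element $\varphi\in\mc S$ such that $A_\varphi-1$ is invertible on $T$.
\end{prop}

\begin{proof}
The character $\chi$ is constant on the coset. Let $a$ be the $\ell$-component of its value, and put $\Lambda=\{1,a,a^{-1}\}$. By Proposition \ref{fixedpoint} the coset meets $\mc S$. Choose $\varphi$ in the intersection so that, with $A=A_\varphi|_Q$, the sum
\[
\sum_{\lambda\in\Lambda}\dim\ker(A-\lambda)
\]
is minimal. By Lemma \ref{duality}, it suffices to show that this sum is zero.

Suppose that $A-\lambda$ is singular for some $\lambda\in\Lambda$. Then it is singular on some $Q_i$. Choose a non-zero $x\in Q_i$ with $Ax=\lambda x$, and a non-zero linear form $y$ on $Q_i$ with $y\circ(A-\lambda)=0$. Extend $y$ by zero on the other summands. By Lemma \ref{detect} there is $E=E_{j,w}$ with $y(Ex)\ne0$. Let $\psi$ be as in Lemma \ref{elementary}. For $m\in\Z$, the element $\varphi\psi^m$ lies in $\mc S$ and in the same coset, and it acts on $Q$ by $A_m=A+mEA$.

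Let $k$ be the rank of $A-\lambda$. Choose vectors $x_1,\dots,x_k$ and linear forms $y_1',\dots,y_k'$ such that the matrix $M=(y_\mu'((A-\lambda)x_\nu))$ is invertible. Adjoin $x$ and $y$ to these lists. The corresponding $(k+1)\times(k+1)$ determinant for $A_m-\lambda$ is a polynomial in $m$ of the form
\[
\lambda\,y(Ex)\det(M)\,m+O(m^2).
\]
This polynomial is non-zero. So $A_m-\lambda$ has rank greater than $k$ for all but finitely many $m$. For each other $\lambda'\in\Lambda$, the rank of $A_m-\lambda'$ is at least that of $A-\lambda'$ for all but finitely many $m$. This contradicts the choice of $\varphi$.
\end{proof}

\section{Passing to Frobenius elements}\label{main}

\subsection{Persistence of the fixed point}

\begin{prop}\label{hensel}
Let $\varphi\in\mc S$, and suppose that $A_\varphi-1$ is invertible on $T$. Then for every $\varphi'\in\mc A$ sufficiently close to $\varphi$ there are $\rho'\in R$ and $h\in\Gamma$ with $\rho'\circ\varphi'=h\rho'h^{-1}$.
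\end{prop}

\begin{proof}
We first check that precomposition with $\varphi'$ preserves $R$. The equation $\rho\circ\varphi=\rho$ and Proposition \ref{standard}(2) give $D_i=D_{\pi_\varphi(i)}^{\chi(\varphi)}$. If $\varphi'$ is close to $\varphi$, then $\pi_{\varphi'}=\pi_\varphi$, and $\chi(\varphi')/\chi(\varphi)$ fixes every $D_i$ by Lemma \ref{powers}. So the same identities hold for $\varphi'$, as required.

Next we write the action of $\varphi'$ in power series. Fix an embedding $\Gamma\subset\GL_n(\Z_\ell)$. The group $\Pi$ is free pro-$\Sigma$ on $\gamma_1,\dots,\gamma_{r-1}$, and evaluation on these elements makes $R$ a submanifold of $M_n(\Q_\ell)^{r-1}$. Let $X=(X_1,\dots,X_{r-1})$ be a tuple of matrices of indeterminates. The preimage of $\Gamma$ under $\GL_n(\Z_\ell[[X]])\to\GL_n(\Z_\ell)$ is a pro-$\Sigma$ group. Hence there is a continuous homomorphism
\[
\rho^{\mathrm{univ}}\colon\Pi\to\GL_n(\Z_\ell[[X]]),\qquad\gamma_i\mapsto\rho(\gamma_i)+X_i\quad(i<r).
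\]
On homomorphisms congruent to $\rho$ modulo $\ell$, precomposition with $\varphi'$ is given by the power series $\rho^{\mathrm{univ}}(\varphi'(\gamma_i))$. These depend continuously on $\varphi'$ for the $(\ell,X)$-adic topology.

Let $e=\dim R$. Choose a parametrization $u\mapsto\rho_u$ of a neighbourhood of $\rho=\rho_0$ in $R$ by $u\in\Z_\ell^e$. After rescaling $u$, the entries of $\rho_u-\rho$ lie in $\ell\Z_\ell\langle u\rangle$, where $\Z_\ell\langle u\rangle$ is the ring of restricted power series. The substitution $X\mapsto\rho_u-\rho$ maps $(\ell,X)^k$ into $\ell^k\Z_\ell\langle u\rangle$. So the entries of $\rho_u\circ\varphi'$ lie in $\Z_\ell\langle u\rangle$, and they depend continuously on $\varphi'$ for the Gauss norm. In the same way, parametrize a neighbourhood of $1=h_0$ in $\Gamma$ by $z\mapsto h_z$, with the entries of $h_z^{\pm1}$ in $\Z_\ell\langle z\rangle$.

Choose a linear map $L\colon M_n(\Q_\ell)^{r-1}\to\Q_\ell^e$, with integral coefficients, that is an isomorphism on the tangent space of $R$ at $\rho$. Then $L$ is injective on a neighbourhood $R_0$ of $\rho$ in $R$. Put
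\[
F_{\varphi'}(u,z)=L(\rho_u\circ\varphi')-L(h_z\rho_uh_z^{-1})\in\Z_\ell\langle u,z\rangle^e .
\]
We have $F_\varphi(0,0)=0$. Under the identification of Lemma \ref{manifold}, the derivative of $F_\varphi$ at the origin is
\[
Z^1_\para(\Pi,\fg)\oplus\fg\to Z^1_\para(\Pi,\fg),\qquad(x,v)\mapsto x\circ\varphi-x-\partial v,
\]
where $\partial v(\gamma)=(1-\rho(\gamma))v$. This map is surjective because $A_\varphi-1$ is surjective on $T$. So some $e\times e$ minor $J(\varphi)$ of the derivative is non-zero.

As $\varphi'\to\varphi$, we have $F_{\varphi'}(0,0)\to0$, while the corresponding minor $J(\varphi')$ tends to $J(\varphi)$. Once $\|F_{\varphi'}(0,0)\|<|J(\varphi')|^2$, Hensel's lemma gives a zero $(u,z)$ of $F_{\varphi'}$ of norm at most $\|F_{\varphi'}(0,0)\|/|J(\varphi')|$. For $\varphi'$ close enough to $\varphi$, the points $\rho_u\circ\varphi'$ and $h_z\rho_uh_z^{-1}$ of $R$ both lie in $R_0$. They have the same image under $L$, so they are equal.
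\end{proof}

\subsection{Main theorem}\label{mainsub}

\begin{thm}\label{mainthm}
Let $\Gamma$, $\mc C$ and $(C_1,\dots,C_s)$ satisfy Assumption \ref{ass}. There is $\delta>0$ such that the following holds for all large $q$ prime to $N_\Gamma$. For at least $\delta q^{2s}$ monic squarefree polynomials $f\in\F_q[t]$ of degree $2s$, there is a regular homomorphism
\[
\pi_1\bigl(\PP^1_{\F_q}\setminus\{f=0\}\bigr)\to\Gamma
\]
under which the image of the inertia group at each root of $f$ is generated by an element of a class in $\mc C$.
\end{thm}

\begin{proof}
Call a surjection $\rho'\colon\Pi\to\Gamma$ \emph{of type $\mc C$} if each $\rho'(\gamma_i)$ lies in a class in $\mc C$. The elements of $R$ are of type $\mc C$. Let $W$ be the set of $\varphi\in\mc A$ such that $\rho'\circ\varphi=h\rho'h^{-1}$ for some $\rho'$ of type $\mc C$ and some $h\in\Gamma$.

By Proposition \ref{standard}(2), $\mc A$ permutes the surjections of type $\mc C$, so $W$ is stable under conjugation. By Propositions \ref{nondeg} and \ref{hensel}, the interior of $W$ meets every coset of $\mc A^0$. By Lemma \ref{cheb}, at least $\delta q^{2s}$ points $b\in B(\F_q)$ have $\Frob_b\in W$.

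For such a $b$, take the corresponding $\rho'$ and $h$. Then $\rho'$ extends to $\Pi\rtimes\wh\Z$ by sending $1\in\wh\Z$ to $h$. By Proposition \ref{standard}(1), this gives the required homomorphism on $\pi_1(\mc U_b)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{proofs}
We now drop Assumption \ref{ass}. The necessity of semisimplicity is a consequence of the theory of weights, and we include the argument for completeness.

\begin{prop}\label{necessary}
Let $U$ be a smooth geometrically connected curve over $\F_q$, with $\ell\nmid q$. If there is a regular homomorphism $\pi_1(U)\to\Gamma$, then $\fg$ is semisimple.
\end{prop}

\begin{proof}
Suppose that the radical $\mf r$ of $\fg$ is non-zero, and put $V=\mf r/[\mf r,\mf r]$. This is a non-zero representation of $\Gamma$ on which $\mf r$ acts trivially. The projection $\fg\to V$ along a Levi subalgebra is a $1$-cocycle. It is not a coboundary, since coboundaries vanish on $\mf r$. Integrating it, we find an open subgroup $\Gamma'\subset\Gamma$ with $H^1(\Gamma',V)\ne0$.

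Let $U'\to U$ be the cover defined by $\Gamma'$. By regularity, $U'$ is geometrically connected over $\F_q$, and $\pi_1(U'_{\ov\F_q})$ surjects onto $\Gamma'$. Inflation therefore gives a non-zero Frobenius-invariant class in $H^1(U'_{\ov\F_q},V)$.

The image of $\Gamma'$ in $\GL(V)$ has semisimple Lie algebra. So each irreducible constituent of $V\otimes\ov\Q_\ell$ has determinant of finite order, and is pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{Laf}. By \cite[3.3.5]{Weil2}, the weights of $H^1(U'_{\ov\F_q},V)$ are then at least $1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Clearly (3) implies (1).

Assume (1). Then $\fg$ is semisimple by Proposition \ref{necessary}. The images of the inertia groups generate $\Gamma$, because $\PP^1_{\ov\F_q}$ is simply connected. Their elements are quasi-unipotent by Grothendieck's local monodromy theorem (\cite[Appendix]{ST}). So (2) holds.

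Assume (2). By Lemma \ref{frattini}, a finite non-empty set of quasi-unipotent elements generates $\Gamma$. Let $\mc C$ consist of the classes of their $a$-th powers, for $a\in\wh\Z^\times$. This set is finite by Lemma \ref{powers}. List each of its members $3n_\Gamma$ times, and apply Theorem \ref{mainthm} to obtain (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Necessity is Proposition \ref{necessary}. Suppose that $\fg$ is semisimple. Form $(\Gamma\times\Gamma)\rtimes\langle\tau\rangle$, where $\tau$ has order $2$ and exchanges the factors. The conjugates of $\tau$ are the involutions $(\gamma,\gamma^{-1})\tau$. Let $\Gamma^\sharp$ be the closed subgroup that they generate. It is normal, so its Lie algebra is an ideal of $\fg\times\fg$ and is semisimple. The subgroup $\Gamma^\flat=\Gamma^\sharp\cap(\Gamma\times\Gamma)$ has index $2$ in $\Gamma^\sharp$ and contains every $(\gamma,\gamma^{-1})$. So the first projection maps $\Gamma^\flat$ onto $\Gamma$.

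By Lemma \ref{frattini}, finitely many of these involutions generate $\Gamma^\sharp$. Let $\mc C$ be the set of their $\Gamma^\sharp$-conjugacy classes. Each class is fixed by $\wh\Z^\times$. So Assumption \ref{ass} can be satisfied for $\Gamma^\sharp$ with $s=g+1$, for every sufficiently large $g$.

Let $f$ be a polynomial given by Theorem \ref{mainthm}, and let $M/\F_q(t)$ be the resulting extension with group $\Gamma^\sharp$. Its inertia groups at the roots of $f$ have order $2$ and meet $\Gamma^\flat$ trivially. Hence the fixed field of $\Gamma^\flat$ is $\F_q(t,\sqrt{cf})$ for some $c\in\F_q^\times$, and $M$ is everywhere unramified over it. Projecting to $\Gamma$ gives a regular homomorphism for the projective curve $y^2=cf(t)$. We may multiply $c$ by any non-zero square, so we obtain a positive proportion of the squarefree polynomials of degree $2g+2$.
\end{proof}

\section{Examples}\label{examples}

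\subsection{Lie algebras}

\begin{cor}\label{liealg}
Let $\fg$ be a semisimple Lie algebra over $\Q_\ell$. For all but finitely many primes $p$, the field $\F_p(t)$ has a regular, finitely ramified Galois extension with finite inertia groups whose Galois group is an $\ell$-adic Lie group with Lie algebra $\fg$.
\end{cor}

\begin{proof}
By Theorem \ref{mainthm} and Lemma \ref{frattini}, it suffices to find a compact group with Lie algebra $\fg$ that is generated by elements of finite order. Taking products, we may assume that $\fg$ is simple. Then $\fg$ is the Lie algebra of $G(E)$, where $G$ is an absolutely simple adjoint group over a finite extension $E$ of $\Q_\ell$.

The group $G(E)$ has an element $\theta\ne1$ of finite order. If $G$ is isotropic, take $-1$ in a split torus of rank one. Otherwise $G(E)=D^\times/E^\times$ for a central division algebra $D$ over $E$ (\cite[Theorem 6.5]{PR}). Since $D$ is a cyclic algebra, it has a non-central element with a central power.

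Let $K\subset\Aut(\fg)$ be the stabilizer of a $\theta$-stable lattice, and let $\Gamma$ be the closed subgroup generated by the $K$-conjugates of $\theta$. The Lie algebra of $\Gamma$ is an ideal of $\fg$. If it were zero, then $\Gamma$ would be finite. An open subgroup of $K$ would then centralize $\theta$, forcing $\theta=1$. So $\Gamma$ has Lie algebra $\fg$.
\end{proof}

\subsection{Chevalley groups}
Let $G$ be a simply connected Chevalley group, and let $\mc O$ be the ring of integers of a finite extension of $\Q_\ell$. The group $G(\mc O)$ is generated by its root subgroups. So it satisfies the conditions of Theorem \ref{thmA} for every $\ell$. For example, $E_8(\Z_2)$ is the Galois group of a regular, finitely ramified extension of $\F_p(t)$ for all large $p$.

\subsection{Division algebras}
Let $D$ be a central division algebra of degree $m\ge2$ over $\Q_\ell$, with $\ell>m+1$. We have $\SL_1(D)=P\rtimes\mu$, where $P$ is the first congruence subgroup and $\mu$ is cyclic of order prime to $\ell$. Moreover $P$ is the commutator subgroup of $\SL_1(D)$ (\cite[\S1.4]{PR}). The quotient of $\SL_1(D)$ by the normal closure of $\mu$ is therefore a perfect pro-$\ell$ group, hence trivial. So $\SL_1(D)$ satisfies the conditions of Theorem \ref{thmA}.

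The group $P$ does not. Its Lie algebra has no non-zero nilpotent elements, so its quasi-unipotent elements have finite order. It is also torsion-free, since $\Q_\ell(\zeta_\ell)$ does not embed in $D$. Thus $P$ is never the target of a regular homomorphism on an open subset of $\PP^1_{\F_q}$. By Theorem \ref{thmB}, it is the target of one on many hyperelliptic curves.

\appendix
\section{Some facts on compact $\ell$-adic Lie groups}\label{groups}

We use freely that $\Gamma$ has an open normal uniform pro-$\ell$ subgroup (\cite{DDMS}).

\begin{lemma}\label{frattini}
There is an open normal subgroup $\Phi\subset\Gamma$ such that a subset generates $\Gamma$ as soon as it generates $\Gamma/\Phi$. In particular, every generating set contains a generating set with at most $n_\Gamma:=[\Gamma:\Phi]$ elements.
\end{lemma}

\begin{proof}
Let $P$ be an open normal uniform subgroup, and let $\Phi$ be its Frattini subgroup, which is open. Suppose that $H$ is a closed subgroup with $H\Phi=\Gamma$. Then $(H\cap P)\Phi=P$, so $H\supset P\supset\Phi$, and $H=\Gamma$.
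\end{proof}

\begin{lemma}\label{powers}
Suppose that $\fg$ is semisimple, and let $\gamma\in\Gamma$ be quasi-unipotent. The set of $a\in\wh\Z^\times$ such that $\gamma^a$ is conjugate to $\gamma$ is an open subgroup.
\end{lemma}

\begin{proof}
The set is a subgroup, so it suffices to show that it contains a neighbourhood of $1$. Choose $m\ge1$ such that $\gamma^m$ lies in a uniform subgroup and $\Ad(\gamma^m)$ is unipotent. Put $Y=m^{-1}\log(\gamma^m)$. Then $\ad Y$ is nilpotent, and $\theta=\Ad(\gamma)\exp(-\ad Y)$ is an automorphism of $\fg$ with $\theta^m=1$ and $\theta Y=Y$. By the Jacobson--Morozov theorem there is $H\in\fg$ with $[H,Y]=Y$. Averaging over $\theta$, we may assume that $\theta H=H$.

For small $z\in\Z_\ell$, both of the elements
\[
\exp(zH)\,\gamma\,\exp(-zH)\qquad\text{and}\qquad\gamma\exp\bigl((e^z-1)Y\bigr)
\]
have image $\theta\exp(e^z\ad Y)$ under $\Ad$. Both are close to $\gamma$, and $\Ad$ has finite kernel, so they are equal. Now let $a\in\wh\Z^\times$ be close to $1$. Then $m$ divides $a-1$, and $a_\ell=e^z$ for a small $z$. For this $z$ the second element is $\gamma^a$.
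\end{proof}

\begin{lemma}\label{lazard}
Suppose that $\fg$ is semisimple. Let $V$ be an irreducible finite-dimensional representation of $\Gamma$ over $\Q_\ell$, and let $\eta\colon\Delta'\to\Gamma$ be a surjection of profinite groups. If $x\in H^1(\Delta',V)$ is non-zero, then $x(\ker\eta)$ spans $V$.
\end{lemma}

\begin{proof}
By Lazard's comparison theorem (\cite[V, 2.4.10]{Lazard}), $H^1(\Gamma,V)$ embeds in $H^1(\fg,V)$, which vanishes by Whitehead's lemma. By inflation--restriction, $x$ restricts to a non-zero equivariant homomorphism $\ker\eta\to V$. The span of its image is a non-zero $\Gamma$-stable subspace of $V$.
\end{proof}

\end{document}
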